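\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\E{\mathbb E}
\def\HH{\mathbf H}
\def\II{\mathbf I}
\def\one{\mathbf 1}
\def\eps{\varepsilon}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\begin{center}
{\large\textbf{Asymptotically optimal covering of compact Lie groups\\ by generic generators}}

\vspace{5mm}

{\footnotesize \textbf{Keywords:} compact group, covering exponent, Solovay--Kitaev theorem, golden gates, Wasserstein metric, restricted projections, entropy}

{\footnotesize \textbf{Mathematics Subject Classification (2020):} 22C05, 43A77, 11K60, 28A80}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The covering exponent of a finite subset of a compact simple Lie group compares the number of words needed to approximate every element with the lower bound given by volume. It is at least $1$, and for the arithmetic sets of Lubotzky, Phillips and Sarnak it lies between $4/3$ and $2$. We prove that for almost every set of $k$ elements it is $1+O(1/\sqrt{k\log k})$, even if inverses are not allowed. Large generic generating sets therefore cover the group at an asymptotically optimal rate, and strictly better than these arithmetic sets. No spectral gap is used. The main tool is a projection theorem for polynomials whose error term is polynomial in the degree, and which has an elementary proof by entropy. We give applications to the Wasserstein metric and to quantum gates.
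\end{abstract}

\section{Introduction}

A dense subgroup of a compact Lie group comes arbitrarily close to every point, and the Solovay--Kitaev theorem says that short words suffice for this. Let $G$ be a compact, connected, simple Lie group of dimension $n$. Let $\Sigma\subset G$ be a finite set containing the identity $e$, and write $\Sigma^\ell$ for the set of products of $\ell$ elements of $\Sigma$. Let $L_\Sigma(\eps)$ be the least $\ell$ such that every point of $G$ is within distance $\eps$ of $\Sigma^\ell$.

\begin{thmletter}[Solovay--Kitaev, Kuperberg \cite{Kuperberg}]\label{SK}
If $\Sigma$ is symmetric and generates a dense subgroup, then $L_\Sigma(\eps)\ll_\Sigma (\log (1/\eps))^{1.441}$ as $\eps\to0$.
\end{thmletter}

\noindent Comparing volumes shows that at least $c\eps^{-n}$ words are needed, so the exponent cannot be smaller than $1$. The exponent $1$ is attained if $\Sigma$ has a spectral gap, as observed by Harrow, Recht and Chuang \cite{HRC}. A spectral gap is known when the matrix entries are algebraic, by work of Bourgain and Gamburd \cite{BG} and of Benoist and de Saxc\'e \cite{BdS}. Whether almost every $\Sigma$ has one is an open question, see \cite{GJS,PikSak}.

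The finer problem is to decide how close one can get to the volume bound itself. Following Sarnak \cite{Sarnak}, define the \emph{covering exponent}
\[ \kappa(\Sigma)=\limsup_{\eps\to0}\frac{\log|\Sigma^{L_\Sigma(\eps)}|}{n\log(1/\eps)}\ge1 . \]
The best available upper bounds come from the Ramanujan conjecture for holomorphic modular forms, proved by Deligne.

\begin{thmletter}[see \cite{LPS,Harman,Sarnak}]\label{golden}
Let $\Sigma\subset\mathrm{SO}(3)$ consist of $e$ and the $p+1$ rotations attached by Lubotzky, Phillips and Sarnak to a prime $p\equiv1\pmod 4$. Then $4/3\le\kappa(\Sigma)\le2$.
\end{thmletter}

\noindent These sets, and the related ``golden gates'' \cite{ParSar}, have an optimal spectral gap. The upper bound $2$ is what an optimal gap yields, and the lower bound $4/3$ is caused by large holes near rational points. We know of no earlier example with $\kappa(\Sigma)<2$. Our main result is that the infimum of the covering exponent is $1$, and that it is approached by almost every choice of generators.

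\begin{thm}\label{main}
Let $G$ be a compact, connected, simple Lie group. There are constants $k_0$ and $C$ depending only on $G$ with the following property. For every $k\ge k_0$ and Haar almost every $(g_1,\dots,g_k)\in G^k$, both of the sets $\Sigma=\{e,g_1^{\pm1},\dots,g_k^{\pm1}\}$ and $\Sigma=\{e,g_1,\dots,g_k\}$ satisfy
\[ \kappa(\Sigma)\le1+\frac{C}{\sqrt{k\log k}} . \]
\end{thm}

\noindent In the symmetric case, for instance, \emph{every} element of $G$ is within $\eps$ of a word of length $(1+\eta)\,n\log(1/\eps)/\log(2k-1)$ once $\eps$ is small, where $\eta\to0$ as $k\to\infty$. For large $k$ the exponent is below $4/3$, so generic rotations cover $\mathrm{SO}(3)$ more efficiently than any of the sets in Theorem \ref{golden}.

Our starting point was Borda's smoothing inequality for the Wasserstein metric $W_p$, $0<p\le1$ \cite{Borda}, which was extended to larger $p$ in \cite{BordaCuenin}. Borda deduced from it that the $N$-point sets of Lubotzky, Phillips and Sarnak approximate the Haar measure $\mu_G$ of $\mathrm{SO}(3)$ at the optimal scale $N^{-1/3}$. For words in generic generators we obtain nearly the optimal scale on every simple group, in the strongest of these metrics. Recall that $W_\infty(\nu,\mu_G)\le\eps$ means that $\nu$ and $\mu_G$ have a coupling which moves no mass farther than $\eps$.

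\begin{cor}\label{wass}
In the setting of Theorem \ref{main}, for all large $\ell$ there is a probability measure $\nu$ on $\Sigma^\ell$ such that, with $N=|\Sigma^\ell|$,
\[ W_\infty(\nu,\mu_G)\le N^{-\frac1n\left(1-C/\sqrt{k\log k}\right)} . \]
\end{cor}

\noindent No measure on $N$ points has $W_1(\nu,\mu_G)$ of smaller order than $N^{-1/n}$.

The main difficulty is Diophantine. We need a large set of words of length $\ell$ whose mutual distances are at least $2^{-O(\ell)}$. Gamburd, Jakobson and Sarnak \cite{GJS} conjectured that for almost all generators in $\mathrm{SU}(2)$ all distinct words are this far apart. Kaloshin and Rodnianski \cite{KR} obtained $2^{-O(\ell^2)}$. The loss occurs because a polynomial of degree $D$ may have a zero of order $D$, so that a union bound separates the values of $N$ such polynomials only at scale $N^{-O(D)}$. Theorem \ref{proj} below separates $N^{1-o(1)}$ of the values at scale $N^{-8}$, even when $D$ is a small power of $\log N$. We arrange for such a small degree by using a few of the generators very rarely.

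We do not prove a spectral gap for generic generators, nor that $\kappa(\Sigma)=1$ for a fixed $k$. The proof also gives no efficient algorithm for finding the words.

Section \ref{results} contains a general form of Theorem \ref{main}, the projection theorem, and the applications. The projection theorem is proved in Section \ref{projproof}, and the covering theorem in Section \ref{coverproof}.

\section{Results}\label{results}

\subsection{Notation}

All logarithms are to base $2$. Throughout, $G$ is a compact, connected Lie group with simple Lie algebra $\mathfrak g$, dimension $n$ and normalized Haar measure $\mu_G$. We fix an embedding $G\subset\mathrm U(d)$ and write $\|\cdot\|$ for the Hilbert--Schmidt norm. Distances in $G$ are measured by $\|x-y\|$. This metric is bi-invariant and comparable to the geodesic one, and the choice between the two does not affect our results. A set is \emph{$\delta$-separated} if its points have mutual distances at least $\delta$, and \emph{$\delta$-dense} if every point of $G$ is within $\delta$ of it.

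For an irreducible unitary representation $\pi$, we denote the dimension, character and highest weight by $d_\pi$, $\chi_\pi$ and $\lambda_\pi$. For a measure $\nu$ we put $\widehat\nu(\pi)=\int\pi(x)^*\,\mathrm d\nu(x)$.

For a real polynomial $P$, let $\|P\|_{\max}$ be the largest absolute value of its coefficients. If $P\neq0$ has degree at most $D$, where $D\ge1$, then
\begin{equation}\label{remez}
\mathrm{Leb}\{t\in[0,1]:|P(t)|\le\eps\|P\|_{\max}\}\le24\,\eps^{1/D}.
\end{equation}
This follows from the Remez inequality $\sup_{[0,1]}|P|\le(4/\mathrm{Leb}(E))^D\sup_E|P|$ for $E\subseteq[0,1]$, together with the classical bound $\|P\|_{\max}\le6^D\sup_{[0,1]}|P|$.

\subsection{Covering and projection theorems}

Let $h,\theta>0$. We say that a finite set $\Sigma\ni e$ has \emph{type $(h,\theta)$} if there is a constant $A$ such that, as $\ell\to\infty$, the set $\Sigma^\ell$ contains a $2^{-A\ell^{1+\theta}}$-separated subset with at least $2^{h\ell-o(\ell)}$ elements. Since $\theta$ may be large, this is a weak Diophantine condition. A bounded number of random generators turns it into nearly optimal covering.

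\begin{thm}\label{cover}
Let $\Sigma$ have type $(h,\theta)$, and let $r\ge r_0(G,\theta)$. For almost every $(x_1,\dots,x_r)\in G^r$, the set $\Sigma'=\Sigma\cup\{x_1,\dots,x_r\}$ satisfies
\[ \limsup_{\eps\to0}\frac{h\,L_{\Sigma'}(\eps)}{n\log(1/\eps)}\le1+\frac Cr , \]
where $C$ depends only on $G$.
\end{thm}

The key step of the proof is the following statement, which involves no group.

\begin{thm}\label{proj}
Let $D\ge1$, and let $\mathcal P$ be a set of $N$ real polynomials of degree at most $D$. Assume that $\|P\|_{\max}\le1$ and $\|P-Q\|_{\max}\ge1/N$ for all distinct $P,Q\in\mathcal P$. Let $\mathcal N(t)$ be the largest size of an $N^{-8}$-separated subset of $\{P(t):P\in\mathcal P\}$. Then
\[ \int_0^1\log\frac{N}{\mathcal N(t)}\,\mathrm dt\ll D^4(\log N)^{3/4} \]
with an absolute implied constant.
\end{thm}

\noindent Evaluation at $t$ is the projection of the coefficient vector onto a point of the moment curve. For fixed $D$, the bound $o(\log N)$ therefore follows from the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, which rests on Fourier decoupling; see \cite{KOV} for earlier work in three dimensions. That theorem is sharp in the scale, which ours is not. What is new in Theorem \ref{proj}, and essential for us, is the polynomial dependence on $D$.

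\subsection{Applications}

\subsubsection{Generic generators}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{wass}]
Put $h_k=\log(2k-1)$ in the symmetric case and $h_k=\log k$ in the other, so that $|\Sigma^\ell|\le3\cdot2^{h_k\ell}$. Let $r=\lfloor\sqrt{k\log k}\rfloor$. By Lemma \ref{base} below, the set built in the same way from $g_1,\dots,g_{k-r}$ almost surely has type $(h_{k-r},J)$, where $J$ depends only on $G$. Apply Theorem \ref{cover} with the remaining $r$ generators. For large $k$ we get, almost surely,
\[ \limsup_{\eps\to0}\frac{h_kL_\Sigma(\eps)}{n\log(1/\eps)}\le\frac{h_k}{h_{k-r}}\left(1+\frac Cr\right)=1+O\left(\frac1{\sqrt{k\log k}}\right). \]
This proves the theorem. It also shows that for large $\ell$ the set $\Sigma^\ell$ is $\eps$-dense, where $\eps$ is the bound in the corollary. Let $\nu$ be the image of $\mu_G$ under a measurable nearest point map $G\to\Sigma^\ell$. Then $W_\infty(\nu,\mu_G)\le\eps$.
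\end{proof}

\subsubsection{Quantum gates}

Let $H$, $S$ and $T$ be the standard Clifford$+T$ gates in $\mathrm{PU}(2)\cong\mathrm{SO}(3)$. Distinct positive words in $HT$ and $SHT$ give distinct rotations \cite{MA}. Their entries are algebraic, so they are exponentially separated by Liouville's inequality. Hence $\{e,HT,SHT\}$ has type $(1,1)$. By Theorem \ref{cover}, if $r$ fixed Haar random gates are added, then every one-qubit gate can be approximated within a small $\eps$ using at most $(3+O(1/r))\log(1/\eps)$ non-Clifford gates. Without the added gates, the worst case requires at least $(4-o(1))\log(1/\eps)$ of them \cite{Selinger,Sarnak}.

\section{Proof of Theorem \ref{proj}}\label{projproof}

We observe a random element of $\mathcal P$ with precision $2^{-m}$ on an interval of length $2^{-s}$ at $t$, and follow the information that is lost as the interval shrinks. At most scales, the next digits of the value are almost independent of the next digits of the derivatives (Section \ref{convexity}). This independence is impossible if the derivatives carry information while the values lie in a sparse set (Section \ref{local}). The values do lie in a sparse set for many $m$, so little information is lost.

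The first step is an elementary analogue of the local product structure of measures used by Ledrappier and Young \cite{LY} and by Einsiedler and Katok \cite{EK}. It relies on a standard inequality of discrete convex analysis \cite{Murota}. The second step combines Kaufman's averaging argument \cite{Kaufman} with conditionally independent copies, as in \cite{Tao}.

Implied constants in this section are absolute. We write $\HH$ for entropy and $\II$ for mutual information. For a finitely valued random variable $Y$, let $\iota(Y)$ be the random variable equal to $-\log\Pr(Y=y)$ on the event $Y=y$. Thus $\E\,\iota(Y)=\HH(Y)$, and $\iota(Y)\le\iota(Y')$ if $Y$ is a function of $Y'$.

We need two simple facts. Suppose that on an event $E$ the variable $Y'$ takes at most $2^q$ values for each value of $Y$. Then $E\cap\{\iota(Y,Y')-\iota(Y)>q+z\}$ has probability at most $2^{-z}$, and hence
\begin{equation}\label{few}
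\E\big[1_E\,(\iota(Y,Y')-\iota(Y))\big]\le q\Pr(E)+2.
\end{equation}
Next, conditioning on one bit increases mutual information by at most $1$. Hence for every event $E$ of positive probability,
\begin{equation}\label{cond}
\Pr(E)\,\II(Y;Y'\mid E)\le\II(Y;Y')+1.
\end{equation}

Put $\Lambda=\lceil\log N\rceil$. The integrand in the theorem is at most $\log N$, so we may assume that $\Lambda/D^{16}$ exceeds a large absolute constant. Set
\[ \tau=\lceil\sqrt\Lambda/D\rceil,\qquad\Delta=D\tau,\qquad M=2^\Delta,\qquad\beta=\Lambda^{-1/4}. \]
Then $\sqrt\Lambda\le\Delta\le2\sqrt\Lambda$ and $\beta\le1/(2D)$, and $\beta\Delta/D$ is large.

\subsection{Independence at most scales}\label{convexity}

Let $X$ be uniformly distributed on $\mathcal P$. For $t\in[0,2]$ and $y=(y_0,\dots,y_D)\in\mathbb Z^{D+1}$, put
\[ X_t[y]=\Big(\big\lfloor2^{y_j}X^{(j)}(t)/j!\big\rfloor\Big)_{j=0}^D,\qquad h_t(y)=\HH(X_t[y]). \]
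Write $\vee$ and $\wedge$ for coordinatewise maximum and minimum. The pair $(X_t[y],X_t[y'])$ is equivalent to $X_t[y\vee y']$, and each of its members determines $X_t[y\wedge y']$. Therefore $h_t$ is nondecreasing and submodular:
\[ h_t(y\vee y')+h_t(y\wedge y')\le h_t(y)+h_t(y'). \]
Let $\mathbf e=(1,0,\dots,0)$, $\mathbf f=(0,1,\dots,1)$, $\one=\mathbf e+\mathbf f$ and $\mathbf v=(0,1,2,\dots,D)$. For $m,s\in\mathbb Z$, with $y=m\one-s\mathbf v$ and $b=3\Delta$, define
\[ I_t(m,s)=h_t(y+b\mathbf e)+h_t(y+b\mathbf f)-h_t(y+b\one)-h_t(y)\ge0. \]
This is the mutual information of $X_t[y+b\mathbf e]$ and $X_t[y+b\mathbf f]$ given $X_t[y]$.

\begin{lem}\label{tele}
For every $t\in[0,2]$ we have $\sum_{s\in\tau\mathbb Z}\sum_{m\in\mathbb Z}I_t(m,s)\le9D^2\Delta\Lambda$.
\end{lem}

\begin{proof}
For large $m$ the vector $X_t[y+m\one]$ determines $X$. For very negative $m$ it only records which derivatives are negative. Hence
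\[ F(y)=\sum_{m\in\mathbb Z}\big(h_t(y+m\one)-h_t(m\one)\big) \]
is a finite sum. The function $F$ is nondecreasing and submodular, and $F(y+\one)=F(y)+\Lambda_0$ with a constant $0\le\Lambda_0\le\Lambda$. In particular, for $y=-s\mathbf v$,
\[ \sum_mI_t(m,s)=F(y+b\mathbf f)+F(y-b\mathbf f)-2F(y). \]
Put $\mathbf v_i=\mathbf v\wedge i\one$, so that $\mathbf v_1=\mathbf f$ and $\mathbf v_D=\mathbf v$. The vectors $\mathbf v_i$ and $(2i-1)\one-\mathbf v_i$ have minimum $\mathbf v_{i-1}$ and maximum $(2i-1)\one-\mathbf v_{i-1}$. Submodularity thus gives
\[ F(y+b\mathbf v_{i-1})+F(y-b\mathbf v_{i-1})\le F(y+b\mathbf v_i)+F(y-b\mathbf v_i). \]
Use this for $i=2,\dots,D$. With $\psi(s)=F(-s\mathbf v)-F(-(s+b)\mathbf v)$ we obtain
\[ \sum_mI_t(m,s)\le\psi(s-b)-\psi(s). \]
Since $0\le\psi\le bD\Lambda$, the sum over $s$ in one residue class modulo $b$ is at most $bD\Lambda$. The set $\tau\mathbb Z$ consists of $3D$ such classes.
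\end{proof}

\subsection{A local estimate}\label{local}

\begin{lem}\label{kauf}
Let $Q(u)=\sum_{j=0}^DQ_ju^j$ be a random real polynomial with finitely many possible values. Put $V_u=\lfloor Q(u)\rfloor$ and $R=(\lfloor Q_j\rfloor)_{j=1}^D$. Assume that
\begin{enumerate}
\item[(i)] the vector $(\lfloor Q_j/M^2\rfloor)_{j=1}^D$ takes each value with probability at most $M^{-\beta}$;
\item[(ii)] for each value of $\lfloor Q_0/M\rfloor$, there are at most $M^{1/2}$ values of $V_0$.
\end{enumerate}
Then $\II(V_0;R)+\int_0^1\II(V_u;R)\,\mathrm du\ge\beta\Delta/2$.
\end{lem}

\begin{proof}
Fix $u\in[0,1]$. Let $\widetilde Q$ be a copy of $Q$ that is conditionally independent of $Q$ given $V_u$, so that $\lfloor\widetilde Q(u)\rfloor=V_u$. Define $\widetilde R$ from $\widetilde Q$. Then
\[ \HH(V_0,R,\widetilde R)\ge\HH(V_0,R)+\HH(\widetilde R\mid Q)=\HH(V_0)+2\HH(R)-\II(V_0;R)-\II(V_u;R). \]
Let $\Pi$ be the product of the laws of $V_0$, $R$ and $\widetilde R$; it does not depend on $u$. We have shown that the law of $(V_0,R,\widetilde R)$ has relative entropy at most $\II(V_0;R)+\II(V_u;R)$ with respect to $\Pi$.

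Let $\mathcal U\subset\mathbb R$ be the $(D+2)$-neighborhood of the range of $V_0$. As $|Q(u)-\widetilde Q(u)|<1$, the triple $(V_0,R,\widetilde R)$ always belongs to
\[ E_u=\Big\{(v,r,\widetilde r):v+\sum_{j=1}^D(r_j-\widetilde r_j)u^j\in\mathcal U\Big\}. \]
So the relative entropy is at least $-\log\Pi(E_u)$, and by Jensen's inequality
\begin{equation}\label{jensen}
\II(V_0;R)+\int_0^1\II(V_u;R)\,\mathrm du\ge-\log\int_0^1\Pi(E_u)\,\mathrm du.
\end{equation}

By (i), the triples with $\max_j|r_j-\widetilde r_j|\le M^2$ have $\Pi$-measure at most $3^DM^{-\beta}$. Fix any other triple, and put $p(u)=v+\sum_j(r_j-\widetilde r_j)u^j$. By \eqref{remez}, we have $|p'|>M^{3/2}$ on $[0,1]$ outside a set of measure at most $24M^{-1/(2D)}$. The set where $|p'|>M^{3/2}$ splits into $O(D)$ intervals $I$ on which $p'$ is monotone and of constant sign.

The image under $p$ of Lebesgue measure on such an $I$ has a density $\varphi\le M^{-3/2}$ which is monotone on $p(I)$. By (ii), $\mathcal U$ meets each interval $[iM,(i+1)M)$ in a set of measure $O(DM^{1/2})$. Consequently
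\[ \int_{\mathcal U}\varphi\ll DM^{1/2}\sum_{i\in\mathbb Z}\sup_{[iM,(i+1)M)}\varphi\ll DM^{1/2}\big(M^{-1}+M^{-3/2}\big). \]
By Fubini's theorem,
\[ \int_0^1\Pi(E_u)\,\mathrm du\ll3^DM^{-\beta}+M^{-1/(2D)}+D^2M^{-1/2}\ll3^DM^{-\beta}. \]
The right side of \eqref{jensen} is therefore at least $\beta\Delta-O(D)\ge\beta\Delta/2$.
\end{proof}

\subsection{The loss of information}

Let $t\in[0,1]$, let $m$ and $s\ge0$ be integers, and put $y=m\one-s\mathbf v$. Write $i_t(m)=\iota(\lfloor2^mX(t)\rfloor)$ and $i_t(m,s)=\iota(X_t[y])$. These variables take values in $[0,\log N]$. Consider the events
\[ \begin{split}
U=U_t(m)&=\{i_t(m+3\Delta)-i_t(m+2\Delta)\le\Delta/2\},\\
E=E_t(m,s)&=\{\iota(X_t[y+\Delta\mathbf f])-\iota(X_t[y])>2\beta\Delta\}.
\end{split} \]
Note that $U$ does not depend on $s$. Put $\bar I(m,s)=\int_0^2I_t(m,s)\,\mathrm dt$.

\begin{lem}\label{rare}
We have $\int_0^1\Pr(U\cap E)\,\mathrm dt\ll(\bar I(m,s)+D^2)/(\beta\Delta)$.
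\end{lem}

\begin{proof}
Let $T=X_t[y]$ and $Q(u)=2^{m+3\Delta}X(t+2^{-s}u)$, and define $V_u$ and $R$ as in Lemma \ref{kauf}. Let $\mathcal C$ be an atom of $T$ for which $p=\Pr(U\cap E\mid\mathcal C)\ge M^{-\beta}$. Conditioned on $\mathcal C\cap U\cap E$, the polynomial $Q$ satisfies (i) by the definition of $E$, and (ii) by the definition of $U$. Lemma \ref{kauf} and \eqref{cond} give
\[ p\,\beta\Delta/2\le\II(V_0;R\mid\mathcal C)+\int_0^1\II(V_u;R\mid\mathcal C)\,\mathrm du+2. \]
This also holds if $p<M^{-\beta}=2^{-\beta\Delta}$. Averaging over the atoms, we get
\[ \Pr(U\cap E)\,\beta\Delta/2\le I_t(m,s)+\int_0^1\II(V_u;R\mid T)\,\mathrm du+2. \]

Let $T'$ and $R'$ be defined as $T$ and $R$, but at the point $t'=t+2^{-s}u$. Then $\II(V_u;R'\mid T')=I_{t'}(m,s)$. The map $Q\mapsto Q(u+\cdot)$ and its inverse increase $\|\cdot\|_{\max}$ by a factor of at most $2^{D+1}$, and the same is true modulo constant polynomials. Hence $T$ and $T'$ determine each other up to $2^{O(D^2)}$ possibilities, and so do $R$ and $R'$. It follows that
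\[ \II(V_u;R\mid T)\le I_{t'}(m,s)+O(D^2). \]
Integrating over $t$ and $u$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Since $D\tau=\Delta$, we have $(m+\Delta)\one-(s+\tau)\mathbf v\ge y+\Delta\mathbf e$. Therefore
\[ i_t(m+\Delta,s)-i_t(m+\Delta,s+\tau)\le\iota\big(X_t[y+\Delta\mathbf e],X_t[y+\Delta\mathbf f]\big)-\iota\big(X_t[y+\Delta\mathbf e]\big). \]
Given $X_t[y]$, the vector $X_t[y+\Delta\mathbf f]$ takes at most $2^{D\Delta}$ values, and at most $2^{2\beta\Delta}$ values outside $E$. Apply \eqref{few} on $U\cap E$ and on $U\setminus E$, and then use Lemma \ref{rare}. This gives
\begin{equation}\label{step}
\begin{split}
\int_0^1\E\big[1_U\big(i_t(m+\Delta,s)-i_t(m+\Delta,s+\tau)\big)\big]\,\mathrm dt
&\ll\beta\Delta+\frac D\beta\big(\bar I(m,s)+D^2\big)\\
&\ll\Lambda^{1/4}\big(D^3+D\bar I(m,s)\big).
\end{split}
\end{equation}

Now let $2\Lambda\le m<6\Lambda$, and let $s_1$ be the least multiple of $\tau$ with $s_1\ge8\Lambda$. The vectors of Taylor coefficients at $t$ of two distinct elements of $\mathcal P$ differ by at least $2^{-D-1}/N$ in some coordinate. Hence $i_t(m+\Delta,0)=\log N$.

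At the other end, all Taylor coefficients are at most $2^{D+1}$ in absolute value. So $X_t[(m+\Delta)\one-s_1\mathbf v]$ is determined by the variable $Z_t$ which records $\lfloor2^{7\Lambda}X(t)\rfloor$ and which of $X'(t),\dots,X^{(D)}(t)$ are negative. Hence $i_t(m+\Delta,s_1)\le\iota(Z_t)$.

Sum \eqref{step} over these $m$ and over $s=0,\tau,\dots,s_1-\tau$. There are $O(D\Lambda^{3/2})$ pairs $(m,s)$, so Lemma \ref{tele} yields
\[ \int_0^1\E\Big[\big(\log N-\iota(Z_t)\big)\sum_{2\Lambda\le m<6\Lambda}1_{U_t(m)}\Big]\,\mathrm dt\ll D^4\Lambda^{7/4}. \]
The first factor in the expectation is nonnegative. The sum of $i_t(m+3\Delta)-i_t(m+2\Delta)$ over all $m$ is at most $\Delta\Lambda$, so $U_t(m)$ fails for at most $2\Lambda$ values of $m$. The second factor is thus always at least $2\Lambda$, and
\[ \int_0^1\big(\log N-\HH(Z_t)\big)\,\mathrm dt\ll D^4\Lambda^{3/4}. \]
Finally, $2^{-7\Lambda}\ge N^{-8}$, so $Z_t$ takes at most $2^{D+1}\mathcal N(t)$ values. Hence $\HH(Z_t)\le\log\mathcal N(t)+D+1$, and the theorem follows.
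\end{proof}

\section{Proof of Theorem \ref{cover}}\label{coverproof}

We add the random generators in stages. The first few make $\theta$ small. One more gives exponential separation, by Theorem \ref{proj}. The next group spreads a separated set over all but a tiny part of $G$, and the last group fills the remaining holes. Constants denoted by $c$ and $C_i$ depend only on $G$.

\subsection{Polynomials on the group}

A function $F:G\to\mathbb C^{d\times d}$ has \emph{degree at most $K$} if its entries are polynomials of degree at most $K$ in the entries of $x$ and $\overline x$. Scalar functions are identified with multiples of the identity matrix. Put $\|F\|_\infty=\sup_x\|F(x)\|$. The following lemma is a Kronecker substitution.

\begin{lem}\label{curve}
There is a positive integer $J=J(G)$ with the following property. Let $K\ge2$ and $D=K^J$. There are a continuous curve $\gamma:[0,1]\to G$ and an $\mathbb R$-linear map $F\mapsto P_F$, from functions of degree at most $K$ to real polynomials of degree at most $D$, such that
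\[ 2^{-D}\|F\|_\infty\le\|P_F\|_{\max}\le\|F\|_\infty,\qquad|P_F(t)|\le\|F(\gamma(t))\|\quad(0\le t\le1). \]
\end{lem}

\begin{proof}
The tangent vectors of the circle subgroups span $\mathfrak g$, so a product of $n$ circle subgroups contains a neighborhood of $e$. As $G$ is compact and connected, there are homomorphisms $\zeta_1,\dots,\zeta_q:\mathbb R/2\pi\mathbb Z\to G$ such that every element of $G$ has the form $\zeta_1(u_1)\cdots\zeta_q(u_q)$. In these coordinates $F$ is a trigonometric polynomial of degree at most $aK$ in each variable, where $a$ is an integer depending only on $G$.

Substitute $u_j=(2aK+1)^{j-1}u$. Distinct frequencies stay distinct. We obtain a trigonometric polynomial $f(u)$ with the same coefficients, whose degree and number of terms are at most $D_0=(2aK+1)^q$. Thus $\sup\|f\|\le\|F\|_\infty\le D_0\sup\|f\|$. The further substitution $u=2\arctan t$ defines $\gamma$.

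The function $(1+t^2)^{D_0}f(2\arctan t)$ is a matrix polynomial of degree at most $2D_0$. Let $p_1,\dots,p_{2d^2}$ be the real and imaginary parts of its entries. Since $(1+t^2)^{D_0}e^{iju}=(1+it)^{D_0+j}(1-it)^{D_0-j}$, we have $\max_i\|p_i\|_{\max}\le D_04^{D_0}\|F\|_\infty$. Letting $t$ range over $\mathbb R$ gives $\sup\|f\|\ll D_0\max_i\|p_i\|_{\max}$. Also $|p_i(t)|\le2^{D_0}\|F(\gamma(t))\|$ on $[0,1]$. The polynomial
\[ P_F(t)=C_0^{-D_0}\sum_{i=1}^{2d^2}t^{(i-1)(2D_0+1)}p_i(t) \]
has the required properties if first $C_0$ and then $J$ is chosen large.
\end{proof}

If $x_0$ is Haar distributed, then so is $x_0\gamma(t)$. Applying the lemma and \eqref{remez} to $x\mapsto F(x_0x)$, we see that every $F\ne0$ of degree at most $K$ satisfies
\begin{equation}\label{remezG}
\mu_G\{x:\|F(x)\|\le\eps\|F\|_\infty\}\le48\,\eps^{1/K^J}.
\end{equation}
This gives the crude form of the Kaloshin--Rodnianski bound that was used in the proof of Theorem \ref{main}. For the use of Remez inequalities in this context, see \cite{ABRS}.

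\begin{lem}\label{base}
Let $k\ge2$. There is $A=A(G,k)$ such that for almost every $g\in G^k$ and all large $\ell$, every nontrivial reduced word $w$ of length at most $\ell$ satisfies $\|w(g)-e\|\ge2^{-A\ell^{1+J}}$.
\end{lem}

\begin{proof}
There is a homomorphism $\mathrm{SU}(2)\to G$ with central kernel, and $\mathrm{SU}(2)$ contains a free group of rank $k$ with entries in $\mathbb Q(i)$. Clearing denominators, we find $g^*\in G^k$ and $A'$ such that $\|w(g^*)-e\|\ge2^{-A'\ell}$ for all the words in question.

Replace the coordinates of $g^*$ one at a time by independent Haar elements, and let $\eps=(4k)^{-\ell^{1+J}}$. By \eqref{remezG}, each replacement multiplies $\|w-e\|$ by a factor larger than $\eps$, except with probability at most $48(4k)^{-\ell}$. There are $k$ replacements and at most $3(2k-1)^\ell$ words, so the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Separation of words}

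For $\mathbf a=(a_1,\dots,a_K)\in G^K$, put $w_{\mathbf a}(x)=a_1xa_2x\cdots a_Kx$. This function has degree at most $K$, however long the words $a_i$ may be.

\begin{lem}\label{decode}
There is $c>0$ such that if all $a_i$ and $b_i$ lie in one ball of $G$ of radius $cK^{-2}$, then $\|w_{\mathbf a}-w_{\mathbf b}\|_\infty\ge c\max_i\|a_i-b_i\|$.
\end{lem}

\begin{proof}
If $a$ is the center of the ball, then $a_ix=(a_ia^{-1})(ax)$, so we may assume that $a=e$. Write $a_ib_i^{-1}=\exp Y_i$ with $Y_i\in\mathfrak g$ small, and put $\xi=\max_i\|Y_i\|$. Then $a_i-b_i=Y_i+O(cK^{-2}\xi)$. Changing one factor at a time, we obtain
\[ w_{\mathbf a}(x)-w_{\mathbf b}(x)=\Big(\sum_{i=1}^K\mathrm{Ad}(x)^{i-1}Y_i\Big)x^K+O(c\xi). \]
Let $T$ be a maximal torus with Lie algebra $\mathfrak t$. The root space decomposition and the Parseval formula on $T$ give
\[ \int_T\Big\|\sum_i\mathrm{Ad}(x)^{i-1}Y_i\Big\|^2\,\mathrm dx\ge\sum_i\mathrm{dist}(Y_i,\mathfrak t)^2. \]
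Since the adjoint representation is irreducible, the average of the right side over the conjugates of $T$ is $(1-\dim T/n)\sum_i\|Y_i\|^2\gg\xi^2$. The claim follows for small $c$.
\end{proof}

\begin{prop}\label{sep}
Let $\Sigma$ have type $(h,\theta)$. For almost every $x\in G$ the following hold.
\begin{enumerate}
\item[(a)] The set $\Sigma\cup\{x\}$ has type $(h,\theta J/(J+1))$.
\item[(b)] If $\theta\le1/(50J)$, then $(\Sigma\cup\{x\})^L$ contains a $2^{-9hL}$-separated set with at least $2^{hL-o(L)}$ elements, as $L\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Implied constants here may depend on $G$, $\Sigma$, $h$ and $\theta$. Let $\alpha=\theta/(J+1)$ in (a) and $\alpha=2\theta$ in (b). For large $\ell$, put
\[ K=\lceil\ell^\alpha\rceil,\qquad D=K^J,\qquad L=K(\ell+1). \]
By the pigeonhole principle, some ball of radius $cK^{-2}$ contains a $\delta$-separated set $\mathcal A\subset\Sigma^\ell$ with $|\mathcal A|=2^{h\ell+o(\ell)}$ and $\log(1/\delta)\ll\ell^{1+\theta}$. The words $w_{\mathbf a}(x)$, $\mathbf a\in\mathcal A^K$, lie in $(\Sigma\cup\{x\})^L$, and there are $N=2^{hL+o(L)}$ of them. By Lemma \ref{decode}, $\|w_{\mathbf a}-w_{\mathbf b}\|_\infty\ge c\delta$ whenever $\mathbf a\ne\mathbf b$.

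(a) By \eqref{remezG} with $\eps=N^{-3D}$, the $N$ points $w_{\mathbf a}(x)$ are $c\delta N^{-3D}$-separated for all $x$ outside a set of measure at most $48/N$. Almost surely this holds for all large $\ell$. The logarithm of the reciprocal of this distance is
\[ \ll\ell^{1+\theta}+K^{J+1}\ell\ll\ell^{1+\theta}\le L^{(1+\theta)/(1+\alpha)}\le L^{1+\theta-\alpha}. \]
The ratio of consecutive values of $L$ tends to $1$, and $e\in\Sigma$. So the conclusion extends to all lengths.

(b) Fix $x_0\in G$. Let $P_{\mathbf a}$ be the polynomial which Lemma \ref{curve} assigns to $x\mapsto d^{-1/2}w_{\mathbf a}(x_0x)$. Then $\|P_{\mathbf a}\|_{\max}\le1$. For $\mathbf a\ne\mathbf b$ and large $\ell$,
\[ \|P_{\mathbf a}-P_{\mathbf b}\|_{\max}\ge cd^{-1/2}2^{-D}\delta\ge1/N, \]
because $D\ll\ell^{1/25}$ and $\log N\gg\ell^{1+2\theta}$. Moreover, $|P_{\mathbf a}(t)-P_{\mathbf b}(t)|\le\|w_{\mathbf a}(x)-w_{\mathbf b}(x)\|$ at $x=x_0\gamma(t)$.

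Let $\mathcal N_\ell(x)$ be the largest size of an $N^{-8}$-separated subset of $\{w_{\mathbf a}(x):\mathbf a\in\mathcal A^K\}$. Apply Theorem \ref{proj} and integrate over $x_0$. We get
\[ \int_G\frac1L\log\frac{N}{\mathcal N_\ell(x)}\,\mathrm d\mu_G(x)\ll D^4L^{-1/4}\ll\ell^{-9/100}. \]
This is summable along $\ell=j^{20}$. Along that sequence, therefore, $\mathcal N_\ell(x)=2^{hL+o(L)}$ for almost every $x$. The ratio of consecutive values of $L$ again tends to $1$, which proves (b).
\end{proof}

\subsection{From separation to covering}

We need a bound for characters near the identity.

\begin{lem}\label{char}
There is $c>0$ such that $|\chi_\pi(g)|/d_\pi\ll(|\lambda_\pi|\,\|g-e\|^2)^{-c}$ for all nontrivial irreducible $\pi$ and all $g$ with $0<\|g-e\|\le c$. The implied constant depends only on $G$.
\end{lem}

\begin{proof}
We may replace $G$ by its simply connected cover, which is compact. Let $\pi_i$ be the fundamental representations, with unit highest weight vectors $v_i$. Then $\pi$ is generated by a vector $v=\bigotimes_iv_i^{\otimes m_i}$, and $m=m_i\gg|\lambda_\pi|$ for some $i$. For this $i$, put $F(x)=1-|\langle\pi_i(xgx^{-1})v_i,v_i\rangle|^2$. By Schur's lemma,
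\[ \frac{|\chi_\pi(g)|}{d_\pi}=\Big|\int_G\langle\pi(xgx^{-1})v,v\rangle\,\mathrm d\mu_G(x)\Big|\le\int_G\exp(-mF(x)/2)\,\mathrm d\mu_G(x). \]
If $g=\exp Y$ with $Y$ small, then $F(x)=q(\mathrm{Ad}(x)Y)+O(\|Y\|^3)$, where
\[ q(Y)=|\mathrm d\pi_i(Y)v_i|^2-|\langle\mathrm d\pi_i(Y)v_i,v_i\rangle|^2\ge0. \]
The quadratic form $q$ is not zero, since $\mathbb Cv_i$ is not invariant. Its average over $\mathrm{Ad}(G)$ is therefore a positive multiple of $\|Y\|^2$, and $\|F\|_\infty\gg\|g-e\|^2$. The degree of $F$ is bounded in terms of $G$. By \eqref{remezG}, the last integral is $\ll(m\|F\|_\infty)^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Apply Proposition \ref{sep}(a) until $\theta\le1/(50J)$, and then apply part (b). The number of generators used depends only on $G$ and $\theta$. If $r_0$ is large, at least $2q$ generators remain, where $q=\lfloor r/4\rfloor$. Call them $y_1,\dots,y_q,z_1,\dots,z_q$, and absorb the used ones into $\Sigma$.

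For all large $\ell$ we can now choose an $N^{-10}$-separated set $\mathcal A\subset\Sigma^\ell$ with $N=|\mathcal A|=2^{h\ell+o(\ell)}$, whose diameter is at most the constant of Lemma \ref{char}. Let $\nu$ be the uniform probability measure on $\mathcal A$. By that lemma,
\begin{equation}\label{HS}
\|\widehat\nu(\pi)\|^2=\frac1{N^2}\sum_{a,b\in\mathcal A}\chi_\pi(a^{-1}b)\le\frac{2d_\pi}N\qquad\text{whenever }|\lambda_\pi|\ge N^{C_1}.
\end{equation}
Put
\[ C_2=(n+2)C_1,\qquad p=nC_2+2,\qquad\delta=N^{-C_2},\qquad\eps=N^{-(q-p)/n}. \]
We may assume that $q\ge4p$, so that $\eps\le\delta^3$.

\emph{Step 1: covering most of a small ball.} Let $\sigma$ be the law of $a_1y_1\cdots a_qy_q$, where the $a_i$ are independent with law $\nu$. Let $E$ be its support. By Schur orthogonality, $\int_G\|A\pi(y)B\|^2\,\mathrm d\mu_G(y)=\|A\|^2\|B\|^2/d_\pi$ for all $d_\pi\times d_\pi$ matrices $A$ and $B$. Averaging over the $y_i$ and using \eqref{HS}, we get
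\[ \E\|\widehat\sigma(\pi)\|^2\le d_\pi(2/N)^q\qquad\text{whenever }|\lambda_\pi|\ge N^{C_1}. \]

Let $\psi$ be the indicator of the ball of radius $\eps$ around $e$, normalized to have integral $1$. It is a central function. Write $\sigma*\psi=f_0+f_1$, where $f_0$ is the part of the Fourier series with $|\lambda_\pi|<N^{C_1}$. The Parseval formula gives
\[ \E\|f_1\|_2^2\le(2/N)^q\|\psi\|_2^2\ll2^qN^{-p}. \]
By Markov's inequality and the Borel--Cantelli lemma, almost surely $4\|f_1\|_2^2\le N^{1-p}$ for all large $\ell$. Fix such $y_1,\dots,y_q$.

The function $f_0$ is real and has integral $1$. Its Lipschitz constant is
\[ \ll\sum_{|\lambda_\pi|<N^{C_1}}d_\pi^2|\lambda_\pi|\ll N^{(n+1)C_1}. \]
Hence $f_0\ge1/2$ on some ball $B$ of radius $\delta$. At a point of $B$ farther than $\eps$ from $E$ we have $\sigma*\psi=0$, and so $f_1\le-1/2$. The set $B'$ of these points therefore satisfies
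\begin{equation}\label{holes}
\mu_G(B')\le N^{1-p}=\delta^n/N.
\end{equation}

\emph{Step 2: a rough covering.} Let $\Sigma_1=\Sigma\cup\{y_1,\dots,y_q\}$, so that $E\subset\Sigma_1^{q(\ell+1)}$. Let $b$ be the center of $B$, and let $\|g-b^2\|\le\delta/2$. If $\|z-b\|\le\delta/2$, then both $z$ and $z^{-1}g$ lie in $B$. By \eqref{holes}, we can choose $z$ so that neither lies in $B'$. Thus every point of a ball of radius $\delta/2$ is within $2\eps$ of $EE$.

The closure of $\bigcup_j\Sigma_1^j$ is a closed subgroup. Since $\delta\to0$ and $\eps/\delta\to0$, it cannot have positive codimension, so $L_{\Sigma_1}$ is finite. Translating the ball by the elements of a $\delta/2$-dense set, we obtain
\[ L_{\Sigma_1}(2\eps)\le L_{\Sigma_1}(\delta/2)+2q(\ell+1). \]
Given a small $\eta>0$, use this with the least $\ell$ for which $2\eps\le\eta$. Then $\log(1/\eta)\sim(q-p)h\ell/n$ and $\delta/2\ge\sqrt\eta$. Hence $L_{\Sigma_1}(\eta)\le L_{\Sigma_1}(\sqrt\eta)+(3n/h)\log(1/\eta)$, and by iteration
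\begin{equation}\label{rough}
L_{\Sigma_1}(\eta)\le(6n/h+o(1))\log(1/\eta)\qquad(\eta\to0).
\end{equation}

\emph{Step 3: filling the holes.} By \eqref{rough}, the words in $\Sigma_1$ of length at most $(6nC_2+o(1))\ell$ form a $\delta/2$-dense set. A maximal $\delta/2$-separated subset $\mathcal W$ of it is $\delta$-dense and has $O(\delta^{-n})$ elements. Then $\mathcal WB=G$. The set $U$ of points farther than $\eps$ from $\mathcal WE$ is contained in $\mathcal WB'$, so $\mu_G(U)\le C_3/N$ by \eqref{holes}.

We finish with random translates, as in Rogers' covering argument \cite{Rogers}. The set $U$ does not depend on $z_1,\dots,z_q$. For a fixed $g\in G$, the probability that all the points $gz_i^{-1}$ lie in $U$ is thus at most $(C_3/N)^q$. Let $g$ run over a fixed $\eps$-dense set with $O(\eps^{-n})=O(N^{q-p})$ elements. The total probability is $O(C_3^qN^{-p})$, which is summable in $\ell$. Almost surely, therefore, the set $\mathcal WE\{z_1,\dots,z_q\}$ is $2\eps$-dense for all large $\ell$. This shows that
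\[ L_{\Sigma'}(2\eps)\le(q+6nC_2+o(1))\ell,\qquad\text{while}\qquad n\log(1/\eps)=(q-p+o(1))h\ell. \]
As $L_{\Sigma'}$ is monotone, the upper limit in the theorem is at most
\[ \frac{q+6nC_2}{q-p}=1+O(1/r). \qedhere \]
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{ABRS} M.~Aka, E.~Breuillard, L.~Rosenzweig and N.~de Saxc\'e, \emph{Diophantine properties of nilpotent Lie groups}, Compos. Math. 151 (2015).

\bibitem{BdS} Y.~Benoist and N.~de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).

\bibitem{Borda} B.~Borda, \emph{Berry--Esseen smoothing inequality for the Wasserstein metric on compact Lie groups}, arXiv:2005.04925.

\bibitem{BordaCuenin} B.~Borda and J.-C.~Cuenin, \emph{Smoothing inequalities for transport metrics in compact spaces}, arXiv:2510.21380.

\bibitem{BG} J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$}, Invent. Math. 171 (2008).

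\bibitem{EK} M.~Einsiedler and A.~Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{GJS} A.~Gamburd, D.~Jakobson and P.~Sarnak, \emph{Spectra of elements in the group ring of $\mathrm{SU}(2)$}, J. Eur. Math. Soc. 1 (1999).

\bibitem{GGW} S.~Gan, S.~Guo and H.~Wang, \emph{A restricted projection problem for fractal sets in $\mathbb R^n$}, Camb. J. Math. 12 (2024).

\bibitem{Harman} G.~Harman, \emph{Approximation of real matrices by integral matrices}, J. Number Theory 34 (1990).

\bibitem{HRC} A.~Harrow, B.~Recht and I.~Chuang, \emph{Efficient discrete approximations of quantum gates}, J. Math. Phys. 43 (2002).

\bibitem{KOV} A.~K\"aenm\"aki, T.~Orponen and L.~Venieri, \emph{A Marstrand-type restricted projection theorem in $\mathbb R^3$}, arXiv:1708.04859.

\bibitem{KR} V.~Kaloshin and I.~Rodnianski, \emph{Diophantine properties of elements of $\mathrm{SO}(3)$}, Geom. Funct. Anal. 11 (2001).

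\bibitem{Kaufman} R.~Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968).

\bibitem{Kuperberg} G.~Kuperberg, \emph{Breaking the cubic barrier in the Solovay--Kitaev algorithm}, arXiv:2306.13158.

\bibitem{LY} F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. 122 (1985).

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Hecke operators and distributing points on the sphere I, II}, Comm. Pure Appl. Math. 39 (1986) and 40 (1987).

\bibitem{MA} K.~Matsumoto and K.~Amano, \emph{Representation of quantum circuits with Clifford and $\pi/8$ gates}, arXiv:0806.3834.

\bibitem{Murota} K.~Murota, \emph{Discrete Convex Analysis}, SIAM, 2003.

\bibitem{ParSar} O.~Parzanchevski and P.~Sarnak, \emph{Super-golden-gates for $\mathrm{PU}(2)$}, Adv. Math. 327 (2018).

\bibitem{PikSak} O.~Pikhurko and K.~Sakamoto, \emph{A zero-one law for the spectral gap property of pairs in $\mathrm{SU}(2)$}, arXiv:2603.17869.

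\bibitem{Rogers} C.~A.~Rogers, \emph{A note on coverings}, Mathematika 4 (1957).

\bibitem{Sarnak} P.~Sarnak, \emph{Letter to Scott Aaronson and Andy Pollington on the Solovay--Kitaev theorem and golden gates}, 2015.

\bibitem{Selinger} P.~Selinger, \emph{Efficient Clifford$+T$ approximation of single-qubit operators}, Quantum Inf. Comput. 15 (2015).

\bibitem{Tao} T.~Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. 19 (2010).

\end{thebibliography}

\end{document}
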